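# Finite-energy uniqueness for the non-cutoff Boltzmann equation with hard potentials, and the optimal rate in Kac's limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spatially homogeneous Boltzmann equation with hard potentials and without angular cutoff has exactly one energy-conserving solution for every initial probability measure of finite energy. This holds in every dimension $d\ge2$, for all $\gamma\in(0,2]$ and all angular singularities $\nu\in(0,2)$. The flow is Lipschitz in a Zolotarev metric, with a constant that depends on the data only through their energy. For three-dimensional hard spheres and inverse-power hard potentials, we deduce that Kac's particle system converges at the optimal rate $N^{-1/2}$. The main tool is a Povzner-type averaging lemma for Hessians of test functions.

## 1. Introduction

### 1.1 Setting

Let $d\ge 2$ and $0<\gamma\le2$, and consider the collision kernel $|v-v_*|^\gamma b(\cos\theta)$. Exchanging the outgoing particles, we restrict to $\theta\in(0,\pi/2]$ and put
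$$\beta(\theta)=|S^{d-2}|\,\big(b(\cos\theta)+b(-\cos\theta)\big)\sin^{d-2}\theta,\qquad H(\theta)=\int_\theta^{\pi/2}\beta .$$
We assume that $\beta\geq 0$ is not a.e. zero and that, for some $\alpha\in[1,2)$,
$$\int_0^{\pi/2}\theta^\alpha\beta\,d\theta<\infty,\qquad \int_0^{\pi/2}\frac{H^2}{H+\beta}\,d\theta<\infty, \tag{A}$$
with the convention $0/0=0$.

Condition (A) holds with $\alpha=1$ whenever $\int\theta\beta=\int H<\infty$. It also holds for the standard non-cutoff kernels $\beta(\theta)\asymp\theta^{-1-\nu}$, for **every** $\nu\in(0,2)$, because then $H^2/\beta\lesssim\theta^{1-\nu}$.

Throughout, $u=v-v_*$, $c=\cos(\theta/2)$ and $s=\sin(\theta/2)$. The outgoing velocities are
$$v'=v_*+c^2u+sc|u|\omega,\qquad v_*'=v_*+s^2u-sc|u|\omega,$$
where $\omega$ is a unit vector orthogonal to $u$. We write $\operatorname{Av}$ for the uniform average over $\omega$ and set
$$D_\theta\varphi=\operatorname{Av}[\varphi(v')+\varphi(v'_*)]-\varphi(v)-\varphi(v_*),\qquad A\varphi=|u|^\gamma\int_0^{\pi/2}D_\theta\varphi\;\beta\,d\theta .$$
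Both are symmetric in $(v,v_*)$. The vector $v_*'-v_*=v-v'$ has length $s|u|$ and average $s^2u$. So Taylor's formula gives
$$|D_\theta\varphi|\le\theta^2|u|^2\|\nabla^2\varphi\|,\tag{1}$$
where $\|\nabla^2\varphi\|$ is the supremum of the operator norm of the Hessian.

Write $\langle v\rangle=(1+|v|^2)^{1/2}$, $f(\varphi)=\int\varphi\,df$ and $m_p(f)=\int\langle v\rangle^pdf$.

**Definition.** A *weak solution* is a family $(f_t)_{t\ge0}$ of probability measures with $m_2(f_t)\le m_2(f_0)<\infty$ such that, for all $\varphi\in C_b^2$ and $t\geq0$,
$$f_t(\varphi)=f_0(\varphi)+\frac12\int_0^t\iint A\varphi\,df_r\,df_r\,dr.\tag{2}$$
We require that $A\varphi\in L^1(f_r\otimes f_r)$ for a.e. $r$, and that the double integral is locally integrable in $r\in[0,\infty)$.

Weak solutions are narrowly continuous in time. Some condition on the energy is necessary for uniqueness, since solutions with increasing energy exist [W, LM].

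We use the Zolotarev-type metric
$$\zeta(f,g)=\sup\{f(\varphi)-g(\varphi):\ \varphi\in C^2,\ |\nabla\varphi(0)|\le1,\ \|\nabla^2\varphi\|\le1\}.$$
If $m_2(f),m_2(g)\le E$, it compares with the quadratic Wasserstein distance as follows (Section 6):
$$C_E^{-1}W_2(f,g)^2\le\zeta(f,g)\le C_EW_2(f,g).\tag{3}$$

### 1.2 Previous results

**Uniqueness.** Finite energy is known to suffice in two cases:

- hard potentials *with* cutoff, by Mischler–Wennberg [MW] and, for measures, Lu–Mouhot [LM];
- Maxwell molecules ($\gamma=0$) without cutoff, by Toscani–Villani [TV], following Tanaka [T].

For hard potentials without cutoff, Lu and Mouhot [LM, Theorem 1.3(a)] proved existence. Precisely, if $0<\gamma\le 2$ and $\int\theta^2(1+|\log\theta|)\beta<\infty$, then every finite-energy measure is the initial datum of a weak solution conserving mass, momentum and energy. Their hypothesis follows from (A).

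Uniqueness in this case has required more:

- Desvillettes–Mouhot [DM] assume a density in a weighted $W^{1,1}$ space.
- Fournier–Mouhot [FMo] assume $\nu<1$ and an exponential moment.
- Heydecker [Hey] assumes $\nu<1$, $\gamma\le1$, a convexity condition on the kernel, and a moment of sufficiently large, kernel-dependent order. To my knowledge this is the best result for measure data.

For $\nu\ge1$, the results I know concern regularized potentials [FG] or data with weighted Sobolev regularity [He]. The recent low-regularity theory of [DGJ] concerns soft potentials.

**Kac's particle system.** For hard spheres, Mischler–Mouhot [MM] proved a logarithmic rate, uniformly in time. Norris [N] obtained the rate $N^{-1/d}$ in a weighted $W_1$-type distance.

For non-cutoff hard potentials, Heydecker [Hey] obtained a logarithmic rate under polynomial moment assumptions. The best rate I know is $\mathbb E W_2^2\lesssim N^{-1/3+\epsilon}$, proved by Liu–Xu–Zhang [LXZ] for $d=3$ and $\nu<1$ under an exponential moment assumption. Essentially the rate $N^{-1/2}$ was known for Nanbu's system, in which only one particle jumps at each collision [FMi].

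### 1.3 New results

**Theorem 1.** *Assume (A). Every probability measure $f_0$ with $m_2(f_0)<\infty$ is the initial datum of exactly one weak solution. This solution conserves momentum and energy. Any two weak solutions with $m_2(f_0),m_2(g_0)\le E$ satisfy*
$$\zeta(f_t,g_t)\le Ce^{Ct}\,\zeta(f_0,g_0)\qquad(t\ge0),$$
*where $C$ depends only on $d,\gamma,\beta$ and $E$.*

No additional moment, regularity or entropy is assumed. The Lipschitz estimate appears to be new even with cutoff, where the stability modulus in [LM] depends on the tail of the datum.

A *Kac process* is a càdlàg process $V_t\in(\mathbb R^d)^N$ that conserves momentum and energy and solves the martingale problem for
$$\mathcal G\Psi(V)=\frac1N\sum_{i<j}|v_i-v_j|^\gamma\int\operatorname{Av}\big[\Psi(V^{ij})-\Psi(V)\big]\beta\,d\theta,\qquad\Psi\in C^2 .$$
Here $V^{ij}$ is $V$ with $(v_i,v_j)$ replaced by the outgoing velocities. Let $\mu_t^N=N^{-1}\sum_i\delta_{V_t^i}$.

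**Theorem 2.** *Let $d=3$ and $0<\gamma\le1$, and suppose $\int\theta^a\beta<\infty$ for some $a\in(0,\frac12)$. If $m_2(f_0)\le E$ and $m_2(\mu_0^N)\le E$ almost surely, then every Kac process satisfies*
$$\mathbb E\,\zeta(\mu_t^N,f_t)\le Ce^{Ct}\Big(\mathbb E\,\zeta(\mu_0^N,f_0)+N^{-1/2}\big(\mathbb E\,m_{12}(\mu_0^N)\big)^{1/2}\Big),\tag{4}$$
*with $C=C(\gamma,\beta,E)$. If instead the initial velocities are independent with law $f_0$, and $m_{12}(f_0)<\infty$, then*
$$\mathbb E\,\zeta(\mu_t^N,f_t)+\mathbb E\,W_2(\mu^N_t,f_t)^2\le Ce^{Ct}N^{-1/2},\tag{5}$$
*with $C=C(\gamma,\beta,m_{12}(f_0))$.*

Theorem 2 covers hard spheres and all physical hard potentials. Indeed, a force $r^{-\ell}$ with $\ell>5$ gives $\gamma=\frac{\ell-5}{\ell-1}$ and $\nu=\frac2{\ell-1}<\frac12$.

The rate for $\zeta$ in (5) is optimal at every time. Conservation of momentum gives $\zeta(\mu_t^N,f_t)\ge|\int v\,d(\mu^N_0-f_0)|$, and the right side has expectation of order $N^{-1/2}$ unless $f_0$ is a Dirac mass.

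### 1.4 Method

Our argument resembles the scheme that Gamba and Pavić-Čolić [GP] used for cutoff polyatomic gases, which builds on Bobylev's form of the Povzner lemma [Bo]. They decompose the outgoing energies into convex combinations. They then average over the collision parameters to make the gain strictly smaller than the loss. They conclude with sub-tangent and one-sided Lipschitz conditions on a convex set.

Here, as in [GP], Povzner averaging gives the moment bounds, and analogous steps appear for **second derivatives of test functions**. The Hessian of the gain term is an exact convex combination of Hessians (Lemma 5). Averaging over $\theta$ gives a strict deficit, which absorbs the derivatives of $|u|^\gamma$ (Lemma 6). This yields a sub-tangent condition for the dual linearized operator (Proposition 7).

The rotating frame in Lemma 5 is an infinitesimal form of Tanaka's coupling [T]. The use of the dual linearized operator follows Norris [N].

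Below, $C$ and $\kappa$ denote large and small positive constants. They may depend on the kernel, on $E$ and on fixed exponents. They never depend on $N$ or on the truncation index $n$.

## 2. Moments of arbitrary weak solutions

In [LM], moment bounds are proved for the solutions constructed there. We need them for every weak solution. The ideas in this section are classical [Bo, MW, LM].

**Lemma 3.** *Let $y=|v_*|^2\le x=|v|^2$ and $\varphi=F(|\cdot|^2)$, with $F\in C^2[0,\infty)$ convex. Then $D_\theta\varphi=-G+R$, where $G,R\ge0$ depend linearly and monotonically on $F''$, and*
$$G=\int_0^{s^2(x-y)}\!\!\int_0^{c^2(x-y)}F''(y+z_1+z_2)\,dz_2\,dz_1 .$$
*Moreover:*

*(i) $R\le4s^2xy\,\sup_{[0,x+y]}F''$.*

*(ii) If $F''(z)\le(\rho^2+z)^{-k}$ with $0\le k\le1$, then $R\le 8s^2c^2xy\,(\rho^2+s^2x+c^2y)^{-k}$.*

*(iii) If $F''(z)$ is a positive multiple of $(1+z)^{p/2-2}$ and $\langle v\rangle\ge2\langle v_*\rangle$, then $G\ge\kappa\theta^2\langle v\rangle^p$.*

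*Proof.* We have $|v'|^2=X+Z$ and $|v_*'|^2=Y-Z$, where
$$X=c^2x+s^2y,\qquad Y=s^2x+c^2y,\qquad Z=2sc|u|\,\omega\cdot v_* .$$
Here $\operatorname{Av}Z=0$. Also $Z^2\le4s^2c^2xy$, because $|u||\omega\cdot v_*|\le|u\wedge v_*|=|v\wedge v_*|$. Taylor's formula gives the decomposition, with $G=F(x)+F(y)-F(X)-F(Y)$ and
$$R=\operatorname{Av}\,Z^2\int_0^1(1-\tau)\big[F''(X+\tau Z)+F''(Y-\tau Z)\big]d\tau .$$
This proves (i).

Both $X+\tau Z$ and $Y-\tau Z$ are at least $(1-\tau)Y$. Under the hypothesis of (ii), $(1-\tau)F''\le(\rho^2+Y)^{-k}$ at both points, which proves (ii).

For (iii), note that $x-y\ge\frac34\langle v\rangle^2$. Restrict the integral to $z_2\ge c^2(x-y)/2$, where $\langle v\rangle^2/4\le1+y+z_1+z_2\le\langle v\rangle^2$. ∎

**Proposition 4.** *Every weak solution with $m_2(f_0)\le E$ conserves momentum and energy, is $W_2$-continuous on $[0,\infty)$, and satisfies*
$$m_p(f_t)\le C_p\big(1+t^{-(p-2)/\gamma}\big)\qquad(p>2,\ t>0).\tag{6}$$
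*Between any two positive times, the weak formulation holds for all $\varphi\in C^2$ with bounded Hessian.*

*Proof. Step 1: energy.* Take $\varphi_\rho=\rho^2|v|^2/(\rho^2+|v|^2)\in C_b^2$. Then $\varphi_\rho=|v|^2-F(|v|^2)$ with
$$F''(z)=2\rho^4(\rho^2+z)^{-3}\le2(\rho^2+z)^{-1}.$$
Hence $D_\theta\varphi_\rho=G-R$, and Lemma 3(ii) gives $R\le16y\min(s^2x/\rho^2,1)$.

If $y\le\rho^2$ and $x\ge4\rho^2$, restricting the integral for $G$ to $z_1,z_2\le\rho^2$ gives $G\ge\kappa\rho^2\min(s^2x/\rho^2,1)$. Put
$$k_\rho(v)=|v|^\gamma\int\min(s^2|v|^2/\rho^2,1)\,\beta\,d\theta.$$
Then, for $|v_*|\le|v|$,
$$A\varphi_\rho\ge k_\rho(v)\big(\kappa\rho^2\mathbf 1_{\{|v_*|\le\rho,\ |v|\ge2\rho\}}-C|v_*|^2\big).\tag{7}$$

Let $\rho$ be large in terms of $E$. The set $\{|v_*|^2\le2E\}$ has $f_t$-mass at least $\frac12$. So (7) shows that $\int_{|v|\ge2\rho}k_\rho\,df_t<\infty$ whenever $A\varphi_\rho\in L^1(f_t\otimes f_t)$. We may therefore integrate (7), using symmetry, to obtain
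$$f_T(\varphi_\rho)-f_0(\varphi_\rho)\ge\kappa\rho^2\int_0^T\!\!\int_{|v|\ge2\rho}k_\rho\,df_t\,dt-C\int_0^T\!\!\int_{|v|<2\rho}k_\rho\,df_t\,dt .$$
The last integrand is at most $C|v|^\gamma$ and tends to zero pointwise as $\rho\to\infty$. Hence $m_2(f_T)\ge m_2(f_0)$, so energy is conserved. Together with narrow continuity, this gives $W_2$-continuity.

Since $k_\rho\ge\kappa|v|^\gamma$ for $|v|\ge2\rho$, we also get
$$\int_0^T\!\!\int_{|v|\ge2\rho}|v|^\gamma df_t\,dt\le C_T\rho^{-2}.$$
Summing over dyadic $\rho$ shows that $m_p(f_t)\in L^1(0,T)$ for every $p<2+\gamma$.

*Step 2: higher moments.* Let $p>2$, $q=\max(\alpha,p-2)$ and $F(z)=(1+z)^{p/2}$. For $|v_*|\le|v|$ we claim that
$$R\le C\theta^\alpha\langle v\rangle^q\langle v_*\rangle^2,\qquad |u|^\gamma\int G\beta\,d\theta\ge\kappa\langle v\rangle^{p+\gamma}-C\langle v\rangle^{p+\gamma-2}\langle v_*\rangle^2 .$$
For $p>4$, the first bound is Lemma 3(i). For $p\le4$, Lemma 3(ii) gives
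$$R\le Cy\,s^2x(1+s^2x)^{p/2-2}\le Cy(s|v|)^q,$$
because $p-2\le q\le2$. The second bound follows from Lemma 3(iii) when $\langle v\rangle\ge2\langle v_*\rangle$, and from $G\geq 0$ otherwise.

Consequently, every probability measure $\mu$ with $m_2(\mu)\le E$ and $m_{p+\gamma}(\mu)<\infty$ satisfies
$$\tfrac12\iint A\langle\cdot\rangle^p\,d\mu\,d\mu\le-\kappa m_{p+\gamma}(\mu)+Cm_{q+\gamma}(\mu)\le C'-\tfrac\kappa2 m_{p+\gamma}(\mu).\tag{8}$$

To apply these bounds to $f_t$, multiply $F''$ by continuous, compactly supported cutoffs increasing to $1$, keeping $F(0)$ and $F'(0)$ fixed. Each resulting test function is a multiple of $|v|^2$ plus a $C_b^2$ function, so it is admissible by Step 1. The corresponding terms $G$ and $R$ increase to those of $F$. Monotone convergence gives
$$m_p(f_{t_1})+\kappa\int_{t_0}^{t_1}m_{p+\gamma}(f_t)\,dt\le m_p(f_{t_0})+C\int_{t_0}^{t_1}m_{q+\gamma}(f_t)\,dt\tag{9}$$
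whenever the right side is finite.

Now $q+\gamma\le\max(\alpha+\gamma,p)$ and $\alpha+\gamma<2+\gamma$. Thus, if $m_p\in L^1_{\rm loc}(0,\infty)$, then (9) shows that $m_p$ is locally bounded and that $m_{p+\gamma}\in L^1_{\rm loc}(0,\infty)$. Starting from $p=2+\gamma/2$, we find that all moments are locally bounded, hence continuous, on $(0,\infty)$.

By (9) and the inequalities of Young and Hölder, the upper right derivative of $m_p$ is at most $C-\kappa m_p^{1+\gamma/(p-2)}$. ODE comparison gives (6).

Finally, a function with bounded Hessian has smooth truncations with uniformly bounded Hessians. So (1), (6) and dominated convergence give the last assertion. Taking $\varphi$ linear and using continuity at $t=0$ gives conservation of momentum. ∎

## 3. Averaging the Hessian

All derivatives in this section are taken in $v$, with $v_*$ fixed. To compute at a point $v\ne v_*$, we replace $\varphi$ by
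$$z\mapsto|u|^{-2}\varphi(v_*+|u|z).$$
This preserves $\|\nabla^2\varphi\|$ and reduces us to the *normalized position* $v_*=0$, $v=u$, $|u|=1$.

Fix a unit vector $e$ and write $e=e_1u+e_2u^\perp$, where $u^\perp$ is a unit vector orthogonal to $u$. Write $\omega=\omega_1u^\perp+\omega'$, with $\omega'$ orthogonal to $u$ and $u^\perp$. Define
$$x=c^2u+sc\,\omega,\qquad y=u-x,\qquad \dot x=c^2e+sc\,(e_1\omega-e_2\omega_1u),\qquad\dot y=e-\dot x .$$
The vector $e_1\omega-e_2\omega_1u$ is orthogonal to $e$, has average zero, and has squared length $1-e_2^2|\omega'|^2$. Therefore $|\dot x|\le c$, $|\dot y|\le s$, $\operatorname{Av}\dot y=s^2e$, and
$$|\dot x|^2+|\dot y|^2+2s^2c^2e_2^2|\omega'|^2=1.\tag{10}$$

**Lemma 5 (convex decomposition).** *In normalized position, for $\varphi\in C^2$,*
$$\partial_eD_\theta\varphi=\operatorname{Av}\big[(\nabla\varphi(x)-\nabla\varphi(u))\cdot e\big]+\operatorname{Av}\big[(\nabla\varphi(y)-\nabla\varphi(x))\cdot\dot y\big],\tag{11}$$
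*and the last term is at most $3s^2\|\nabla^2\varphi\|$ in absolute value. Moreover,*
$$\begin{aligned}\partial_e^2D_\theta\varphi+\partial_e^2\varphi(u)={}&\operatorname{Av}\big[\dot x\cdot\nabla^2\varphi(x)\dot x+\dot y\cdot\nabla^2\varphi(y)\dot y\big]\\&+s^2c^2e_2^2\operatorname{Av}\int_0^1\omega'\cdot\big[\nabla^2\varphi(x-\tau sc\,\omega')+\nabla^2\varphi(y+\tau sc\,\omega')\big]\omega'\,d\tau .\end{aligned}\tag{12}$$

By (10), the right side of (12) is a convex combination of second derivatives of $\varphi$ in unit directions.

*Proof.* Using smooth local frames, one sees that $D_\theta\varphi$ is $C^2$ for $u\ne0$. Let $J$ be the rotation of the plane spanned by $u,u^\perp$ with $Ju=u^\perp$ and $Ju^\perp=-u$. The vector
$$W(\tau)=\omega_1J(u+\tau e)+|u+\tau e|\,\omega'$$
is uniformly distributed on the sphere of radius $|u+\tau e|$ in the hyperplane orthogonal to $u+\tau e$. It satisfies
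$$W(0)=\omega,\qquad W'(0)=e_1\omega-e_2\omega_1u,\qquad W''(0)=e_2^2\omega'.$$
The outgoing velocities for the pair $(u+\tau e,0)$ are $c^2(u+\tau e)+scW(\tau)$ and $s^2(u+\tau e)-scW(\tau)$. Differentiating once gives (11).

In the last term of (11), replace $y$ by $0$ and $x$ by $u$. Since $|y|=|x-u|=s$ and $|\dot y|\le s$, the error is at most $2s^2\|\nabla^2\varphi\|$. What remains is at most $s^2\|\nabla^2\varphi\|$, because $\operatorname{Av}\dot y=s^2e$.

Differentiating twice gives the first line of (12), plus
$$sc\,e_2^2\operatorname{Av}[\omega'\cdot(\nabla\varphi(x)-\nabla\varphi(y))].$$
The points $x-sc\,\omega'$ and $y+sc\,\omega'$ depend on $\omega$ only through $\omega_1$, and $\omega'$ has mean zero given $\omega_1$. We may therefore subtract the gradients at these two points. This gives the second line of (12). ∎

### Truncation

For $n\ge1$ put
$$\beta_n=\frac{n^2\beta}{(n+H)^2},\qquad H_n(\theta)=\int_\theta^{\pi/2}\beta_n=\frac{nH}{n+H},\qquad\Phi_n(u)=\Big(\frac{|u|^2}{1+|u|^2/n^2}\Big)^{\gamma/2}.$$
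Then $\beta_n\uparrow\beta$ and $\Phi_n\uparrow|u|^\gamma$. This truncation preserves (A) uniformly in $n$:
$$\frac{H_n^2}{H_n+\beta_n}\le\frac{H^2}{H+\beta}.$$
We also have
$$|u||\nabla\Phi_n|+|u|^2|\nabla^2\Phi_n|\le C\Phi_n,\qquad \Phi_n\int\beta_n\le\Lambda_n:=n^{1+\gamma}.$$

Define $A_n\varphi=\Phi_n\int D_\theta\varphi\,\beta_n\,d\theta$. If $\|\nabla^2\varphi\|\le1$, then (1) and Lemma 5 give
$$\big|\nabla_v^j(\Phi_nD_\theta\varphi)\big|\le C\,\Phi_n(u)\,(\theta|u|)^{2-j},\qquad j=0,1,2.\tag{13}$$
In particular $A_n\varphi(\cdot,v_*)\in C^2(\mathbb R^d)$. Its Hessian is bounded uniformly in $v_*$ and vanishes at $v=v_*$.

**Lemma 6 (Hessian averaging).** *There are $C$ and $\varepsilon_0\in(0,1]$, independent of $n$, with the following property. If $\|\nabla^2\varphi\|\le1$ and $|e|=1$, then*
$$\partial_e^2A_n\varphi(v,v_*)\le\Lambda_n\big(1-\partial_e^2\varphi(v)\big)+C|u|^\gamma .$$
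*If moreover $|\varphi|\le\varepsilon_0|u|^2$ on the ball $B(v_*,2|u|)$, then the term $C|u|^\gamma$ can be omitted.*

*Proof.* We may assume $u\ne0$ and pass to the normalized position. Let $\psi(z)=|z|^2/2-\varphi(z)$ and $K=\nabla^2\psi$. Then $0\le K\le2$, and $D_\theta\varphi=-D_\theta\psi$ by conservation of energy. Put
$$k=1-\partial_e^2\varphi(u),\qquad I(\theta)=\operatorname{Av}[\dot x\cdot K(x)\dot x]\in[0,2],\qquad S=\sup_{|z|\le1}(|\varphi|+|\nabla\varphi|).$$
For $\psi$, every term on the right of (12) is nonnegative. Hence
$$\partial_e^2D_\theta\varphi\le k-I(\theta).\tag{14}$$

*Step 1: the deficit $I$ controls the first derivative.* For fixed $\omega$, the curve $\theta\mapsto x$ starts at $u$ and has velocity
$$T=\partial_\theta x=\tfrac12(-\sin\theta\,u+\cos\theta\,\omega),\qquad|T|=\tfrac12 .$$
Since $K^2\le2K$ and $|\dot y|\le\theta/2$,
$$|K(x)e|\le|K(x)\dot x|+2|\dot y|\le(2\,\dot x\cdot K(x)\dot x)^{1/2}+\theta.$$
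Apply (11) to $\psi$, and write $\nabla\psi(x)-\nabla\psi(u)$ as an integral along this curve. Jensen's inequality gives
$$|\partial_eD_\theta\varphi|\le\int_0^\theta\sqrt{I(\theta')}\,d\theta'+C\theta^2.\tag{15}$$

*Step 2: the averaged deficit is positive when $S$ is small.* A direct computation gives
$$g:=\dot x\cdot T=\tfrac c2\,(c\,e_2\omega_1-s\,e_1).$$
Since $\operatorname{Av}\omega_1=0$, $\operatorname{Av}\omega_1^2=1/(d-1)$ and $s\le c$,
$$\operatorname{Av}g^2=\frac{c^2}4\Big(s^2e_1^2+\frac{c^2e_2^2}{d-1}\Big)\ge\frac{\sin^2\theta}{16(d-1)}.$$
Expand the inequality $(\dot x-2gT)\cdot K(x)(\dot x-2gT)\ge0$. Using $T\cdot KT\le\frac12$ and $K(x)T=T-\partial_\theta[\nabla\varphi(x)]$, we get
$$\dot x\cdot K(x)\dot x\ge2g^2-4g\,\dot x\cdot\partial_\theta[\nabla\varphi(x)].$$
Thus
$$I(\theta)\ge\frac{\sin^2\theta}{8(d-1)}-P(\theta),\qquad P=4\operatorname{Av}\big[g\,\dot x\cdot\partial_\theta[\nabla\varphi(x)]\big],\qquad|P|\le1 .$$

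Let $\kappa_0=\frac1{16(d-1)}\int\beta_1\sin^2\theta\,d\theta>0$. Fix $\chi\in C_c^\infty(0,\pi/2)$ with $\|\beta_1-\chi\|_{L^1}\le\kappa_0$. The function $g\dot x$ and its $\theta$-derivative are bounded by absolute constants. So integration by parts gives $|\int\chi P|\le CS$. Since $I\ge0$ and $\beta_n\geq\beta_1$,
$$\int\beta_nI\ge\int\beta_1I\ge\kappa_0-CS.\tag{16}$$

*Step 3: absorption.* By the product rule and (14),
$$\Phi_n^{-1}\partial_e^2A_n\varphi\le k\int\beta_n-\int\beta_nI+C_1\int\big(|D_\theta\varphi|+|\partial_eD_\theta\varphi|\big)\beta_n\,d\theta.$$
Here the left side is in the original variables and the right side is in the normalized ones.

Split the last integral at an angle $\vartheta\in(0,\pi/2]$. By (11), the angles $\theta>\vartheta$ contribute at most $CH(\vartheta)S$. By (1), (15) and Fubini's theorem, the other angles contribute at most
$$C_1\int_0^\vartheta H_n\sqrt I\,d\theta+C\int_0^\vartheta\theta^2\beta\,d\theta.$$
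Furthermore,
$$C_1H_n\sqrt I\le\tfrac12\beta_nI+C\frac{H_n^2}{H_n+\beta_n}.$$
This follows from Young's inequality where $\beta_n\ge H_n$, and from $I\le2$ elsewhere. Therefore
$$\Phi_n^{-1}\partial_e^2A_n\varphi\le k\int\beta_n-\frac12\int\beta_nI+C\int_0^\vartheta\Big(\frac{H^2}{H+\beta}+\theta^2\beta\Big)d\theta+CH(\vartheta)S.\tag{17}$$
Taking $\vartheta=\pi/2$, where $H$ vanishes, proves the first assertion.

For the second, use (A) to fix $\vartheta$ so small that the third term on the right of (17) is at most $\kappa_0/4$. In normalized position the hypothesis reads $|\varphi|\le\varepsilon_0$ on $B(0,2)$. Taylor's formula with step $\sqrt{\varepsilon_0}$ then gives $S\le4\sqrt{\varepsilon_0}$. By (16), the last three terms of (17) sum to at most
$$-\kappa_0/4+C(1+H(\vartheta))\sqrt{\varepsilon_0}.$$
This is negative for small $\varepsilon_0$. ∎

## 4. The sub-tangent condition and the proof of Theorem 1

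Put
$$\delta=\frac{2-\alpha}3,\qquad w(v)=2\langle v\rangle^2-\langle v\rangle^{2-\delta},\qquad\varepsilon=\frac{\varepsilon_0}{18}.$$
Let $\mathcal X$ be the space of $C^2$ functions with bounded Hessian, normed so that its unit ball is
$$\mathcal B=\{\varphi\in C^2:\ \|\nabla^2\varphi\|\le1,\ |\varphi|\le\varepsilon w\}.$$
Let $\|\cdot\|_*$ be the dual norm. Since $\langle v\rangle^2\le w\le2\langle v\rangle^2$, probability measures satisfy
$$\varepsilon\,\zeta(f,g)\le\|f-g\|_*\le C\zeta(f,g).\tag{18}$$

For a probability measure $\mu$ of finite energy, define
$$L_n^\mu\varphi(v)=\int\big[A_n\varphi(v,v_*)-A_n\varphi(0,v_*)\big]\,\mu(dv_*).$$
By (13), $L_n^\mu$ maps $\mathcal X$ into itself, and we may differentiate twice under the integral.

The subtracted constant is invisible to a difference of probability measures. Its role is to lower the moment needed below from $2+\gamma$ to $\alpha+\gamma$, which is integrable in time by (6).

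**Proposition 7.** *Suppose $m_{\alpha+\gamma}(\mu)<\infty$. For $\varphi\in\mathcal B$ and $0<\tau\le1/\Lambda_n$,*
$$\varphi+\tau L_n^\mu\varphi\in\big(1+C\tau\,m_{\alpha+\gamma}(\mu)\big)\,\mathcal B .$$

*Proof.* Let $\psi=\varepsilon w-\varphi\ge0$. We claim that, for all $v,v_*$ and all unit vectors $e$,
$$\partial_e^2A_n\varphi(v,v_*)\le\Lambda_n(1-\partial_e^2\varphi(v))+C\langle v_*\rangle^\gamma,\tag{19}$$
$$A_n\varphi(v,v_*)-A_n\varphi(0,v_*)\le\Lambda_n\psi(v)+C\langle v_*\rangle^{\alpha+\gamma}\langle v\rangle^2.\tag{20}$$
Integrating in $v_*$ and using $\tau\Lambda_n\le1$ then gives the required upper bounds on the Hessian and on the values of $\varphi+\tau L_n^\mu\varphi$. The lower bounds follow on replacing $\varphi$ by $-\varphi$.

If $|u|\le\langle v_*\rangle$, then (19) follows from the first part of Lemma 6. Otherwise $\langle z\rangle\le3|u|$ on $B(v_*,2|u|)$. Hence $|\varphi|\le18\varepsilon|u|^2=\varepsilon_0|u|^2$ there, and the second part of Lemma 6 applies.

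To prove (20), we distinguish three cases. The constant $\Gamma\ge2$ is chosen in the first.

*Case 1: $\langle v\rangle\ge\Gamma\langle v_*\rangle^{3/2}$.* We have $0\le\psi\le C\langle\cdot\rangle^2$ and $\|\nabla^2\psi\|\le C$, hence $|\nabla\psi|\le C\langle\cdot\rangle$. Positivity of $\psi$ and Taylor's formula at $v_*$ give
$$\psi(v_*)-\operatorname{Av}\psi(v_*')\le C\min(\langle v_*\rangle^2,\theta^2\langle v\rangle^2).$$
Next, $w=F(|v|^2)$ with $F''(z)=\frac\delta2(1-\frac\delta2)(1+z)^{-1-\delta/2}$. Lemma 3(ii) with $k=\rho=1$, and Lemma 3(iii) with $p=2-\delta$, give
$$D_\theta w\le-\kappa\theta^2\langle v\rangle^{2-\delta}+C\min(\langle v_*\rangle^2,\theta^2\langle v\rangle^2).$$
The minimum is at most
$$\theta^\alpha\langle v\rangle^\alpha\langle v_*\rangle^{2-\alpha}\le\Gamma^{-2\delta}\theta^\alpha\langle v\rangle^{2-\delta}.$$
Since $\psi(v')\ge0$, it follows that
$$D_\theta\varphi=\varepsilon D_\theta w-D_\theta\psi\le\psi(v)+\big(C\Gamma^{-2\delta}\theta^\alpha-\varepsilon\kappa\theta^2\big)\langle v\rangle^{2-\delta}.$$
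Fix $\Gamma$ so large that $C\Gamma^{-2\delta}\int\theta^\alpha\beta\le\varepsilon\kappa\int\theta^2\beta_1$. Then $A_n\varphi(v,v_*)\le\Lambda_n\psi(v)$. Finally,
$$|A_n\varphi(0,v_*)|\le C|v_*|^{2+\gamma}\le C\langle v_*\rangle^\gamma\langle v\rangle^2.$$

*Case 2: $\langle v\rangle<\Gamma\langle v_*\rangle^{3/2}$ and $|v|\ge|v_*|/2$.* By (1), both terms on the left of (20) are bounded in absolute value by
$$C\langle v\rangle^{2+\gamma}\le C\langle v\rangle^2\langle v_*\rangle^{3\gamma/2}.$$
This suffices, because $3\gamma/2\le1+\gamma\le\alpha+\gamma$.

*Case 3: $|v|<|v_*|/2$.* On the segment from $0$ to $v$, the distance to $v_*$ is comparable to $|v_*|$. By (13) with $j=0$ and $j=1$, the increment of $\Phi_nD_\theta\varphi$ along this segment is at most
$$C|v_*|^\gamma\min(\theta^2|v_*|^2,\ \theta|v_*||v|)\le C\theta^\alpha|v_*|^{\alpha+\gamma}|v|^{2-\alpha}.$$
Integrating against $\beta_n\le\beta$ gives (20). ∎

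**Lemma 8.** *Fix $n$. Let $(\mu_t)_{t_0\le t\le t_1}$ be probability measures of finite energy such that $m(t)=m_{\alpha+\gamma}(\mu_t)$ is bounded and measurable. Let $(z_t)$ be a bounded family in $\mathcal X^*$, and let $\ell\ge0$ be integrable. Suppose that*
$$\Big|z_{t'}(\varphi)-z_t(\varphi)-\int_t^{t'}z_r(L_n^{\mu_r}\varphi)\,dr\Big|\le\int_t^{t'}\ell(r)\,dr$$
*for all $\varphi\in\mathcal B$ and $t<t'$. Then, with $C$ independent of $n$,*
$$\|z_{t_1}\|_*\le\Big(\|z_{t_0}\|_*+\int_{t_0}^{t_1}\ell\Big)\exp\Big(C\int_{t_0}^{t_1}m\Big).$$

*Proof.* By Proposition 7 with $\tau=1/\Lambda_n$, the operators $L_r=L_n^{\mu_r}$ are bounded on $\mathcal X$, uniformly in $r$. Hence $t\mapsto z_t$ is absolutely continuous in norm.

For $\varphi\in\mathcal B$, $\tau\le1/\Lambda_n$ and $r\in[t,t+\tau]$, Proposition 7 gives
$$\begin{aligned}z_t(\varphi)+\tau z_r(L_r\varphi)&=z_t(\varphi+\tau L_r\varphi)+\tau(z_r-z_t)(L_r\varphi)\\&\le(1+C\tau m(r))\|z_t\|_*+o(\tau),\end{aligned}$$
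uniformly in $r$ and $\varphi$. Average over $r$, use the hypothesis, and take the supremum over $\varphi$. This yields
$$\frac d{dt}\|z_t\|_*\le Cm(t)\|z_t\|_*+\ell(t)\quad\text{for a.e. }t.$$
Gronwall's lemma concludes the proof. ∎

We now linearize. Let $f,g$ be probability measures with finite moments of order $2+\gamma$, and let $\varphi\in\mathcal B$. The symmetry of $A_n\varphi$, the identity $(f-g)(1)=0$, and (1) give
$$\Big|\tfrac12\iint A\varphi\,d(f\otimes f-g\otimes g)-(f-g)\big(L_n^{(f+g)/2}\varphi\big)\Big|\le\eta_n(f,g),\tag{21}$$
where
$$\eta_n(f,g)=\iint|u|^2\int\theta^2\big(|u|^\gamma\beta-\Phi_n\beta_n\big)\,d\theta\;d(f\otimes f+g\otimes g).$$
We have $\eta_n(f,g)\le C(m_{2+\gamma}(f)+m_{2+\gamma}(g))$, and $\eta_n(f,g)\to0$ as $n\to\infty$.

**Proof of Theorem 1.** Existence is the result of [LM] quoted in Section 1.2. Conservation is part of Proposition 4.

Let $f_t,g_t$ be weak solutions and let $0<t_0<t_1$. By Proposition 4 and (21), Lemma 8 applies with
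$$z_t=f_t-g_t,\qquad \mu_t=\tfrac12(f_t+g_t),\qquad \ell(t)=\eta_n(f_t,g_t).$$
Let $n\to\infty$. By (6) and dominated convergence,
$$\|f_{t_1}-g_{t_1}\|_*\le\|f_{t_0}-g_{t_0}\|_*\exp\Big(C\int_{0}^{t_1}m_{\alpha+\gamma}(\mu_t)\,dt\Big).$$
If $\alpha+\gamma\le2$, the integrand is at most $E$. Otherwise, (6) bounds it by $C(1+t^{-1+(2-\alpha)/\gamma})$. Since $\alpha<2$, the integral is at most $C(1+t_1)$ in both cases.

Finally, let $t_0\to0$, using $W_2$-continuity, (3) and (18). This proves the stability estimate, and uniqueness follows. ∎

## 5. Proof of Theorem 2

Here (A) holds with $\alpha=1$, and $m_{1+\gamma}\le m_2\le E$. So the exponential factor in Lemma 8 is bounded by a deterministic $e^{Ct}$.

For $\varphi\in C^2$, the process
$$M_t(\varphi)=\mu_t^N(\varphi)-\mu_0^N(\varphi)-\frac12\int_0^t\iint A\varphi\,d\mu_r^N\,d\mu_r^N\,dr$$
is a martingale. Applying (8) with $p=12$ gives
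$$\mathbb E\,m_{12}(\mu_t^N)\le C(1+t)\,\bar m,\qquad\bar m:=\mathbb E\,m_{12}(\mu_0^N).\tag{22}$$

We remove the martingale by subtracting an Ornstein–Uhlenbeck process, a device familiar from stochastic PDEs [DD]. Fix $\lambda$ with
$$\tfrac32<\lambda<2-a .$$
This is possible because $a<\frac12$.

*Step 1: Fourier representation.* Let $\varphi_\xi(v)=\langle v\rangle^5e^{i\xi\cdot v}$. For $\varphi\in\mathcal X$, let $\widetilde\varphi$ be the Fourier transform of $\langle v\rangle^{-5}(\varphi-\varphi(0))$, normalized so that
$$\varphi-\varphi(0)=\int\widetilde\varphi(\xi)\,\varphi_\xi\,d\xi.$$
We claim that, for $\varphi\in\mathcal B$ and $m_2(\mu)\le E$,
$$\|\langle\xi\rangle^2\widetilde\varphi\|_{L^2}\le C,\qquad\big\|\langle\xi\rangle^\lambda\,\widetilde{L_n^\mu\varphi}\big\|_{L^2}\le C.\tag{23}$$
The first bound holds because $\langle v\rangle^{-5}(\varphi-\varphi(0))$ and its first two derivatives are $O(\langle v\rangle^{-3})$.

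For the second, write $L=L_n^\mu$. By (13) and $\gamma\le1$, we have $|\nabla L\varphi|\le C\langle v\rangle^2$. Since $L\varphi(0)=0$, it follows that $|L\varphi|\le C\langle v\rangle^3$. For $|z|\le1$, (13) with $j=1,2$ also gives
$$|\nabla L\varphi(v+z)-\nabla L\varphi(v)|\le C\langle v\rangle^2\int\min(\theta,|z|)\,\beta\,d\theta\le C\langle v\rangle^2|z|^{1-a}.$$
Since $\langle v\rangle^{-2}\in L^2(\mathbb R^3)$, the function $h=\langle v\rangle^{-5}L\varphi$ satisfies
$$\|h\|_{H^1}\le C,\qquad\|\nabla h(\cdot+z)-\nabla h\|_{L^2}\le C|z|^{1-a}.$$
Because $\lambda-1<1-a$, this bounds the Gagliardo seminorm of $\nabla h$ of order $\lambda-1$. So $\|h\|_{H^\lambda}\le C$, which proves (23).

*Step 2: the corrector.* Define $Y_t(\xi)$ pathwise as the solution of
$$Y_t(\xi)+\langle\xi\rangle^a\int_0^tY_r(\xi)\,dr=M_t(\varphi_\xi).\tag{24}$$
Equivalently, $Y_t(\xi)=\int_0^te^{-\langle\xi\rangle^a(t-r)}\,dM_r(\varphi_\xi)$.

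With $U=\langle v\rangle+\langle v_*\rangle$, the collision increment $\Delta\varphi_\xi=\varphi_\xi(v')+\varphi_\xi(v_*')-\varphi_\xi(v)-\varphi_\xi(v_*)$ satisfies
$$|\Delta\varphi_\xi|\le CU^5\min(1,\theta U\langle\xi\rangle).\tag{25}$$
The predictable quadratic variation of $M(\varphi_\xi)$ therefore has density
$$\frac1{2N}\iint|u|^\gamma\int\operatorname{Av}|\Delta\varphi_\xi|^2\,\beta\,d\theta\;d\mu^N_t\,d\mu^N_t\le\frac CN\,\langle\xi\rangle^a\,m_{12}(\mu_t^N).$$
Here we used $\min(1,z)^2\le z^a$ and $10+\gamma+a\le12$.

By the Itô isometry and (22), $\mathbb E|Y_t(\xi)|^2\le C(1+t)\bar m/N$, uniformly in $\xi$. Since $\lambda>\frac32$, the quantity $\mathcal Y_t=\|\langle\xi\rangle^{-\lambda}Y_t\|_{L^2}$ satisfies
$$\mathbb E\,\mathcal Y_t^2\le C(1+t)\,\bar m/N.\tag{26}$$

All velocities are bounded by $\sqrt{NE}$. So (24) and (25) also give the pathwise bound
$$|M_t(\varphi_\xi)|+|Y_t(\xi)|\le C_{N,T}\langle\xi\rangle^a\qquad(t\le T).$$
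Moreover, $\int\langle\xi\rangle^a|\widetilde\varphi|\,d\xi\le C$ for $\varphi\in\mathcal B$, by (23) and $2-a>\frac32$. Hence
$$y_t(\varphi)=\int\widetilde\varphi(\xi)\,Y_t(\xi)\,d\xi$$
defines a locally bounded family in $\mathcal X^*$. Fubini's theorem and $M_t(1)=0$ give $M_t(\varphi)=\int\widetilde\varphi(\xi)M_t(\varphi_\xi)\,d\xi$, pathwise and simultaneously for all $\varphi\in\mathcal X$.

By (23) and $\lambda+a<2$, for $\varphi\in\mathcal B$ and $m_2(\mu)\le E$ we have
$$|y_t(\varphi)|+|y_t(L_n^\mu\varphi)|+\int\langle\xi\rangle^a|\widetilde\varphi|\,|Y_t|\,d\xi\le C\,\mathcal Y_t.\tag{27}$$

*Step 3: stability.* Put $z_t=\mu_t^N-f_t-y_t$. By (24), the martingale cancels: for $0<t<t'$ and $\varphi\in\mathcal B$,
$$z_{t'}(\varphi)-z_t(\varphi)=\int_t^{t'}\Big[\tfrac12\iint A\varphi\,d(\mu_r^N\otimes\mu_r^N-f_r\otimes f_r)+\int\langle\xi\rangle^a\widetilde\varphi\,Y_r\,d\xi\Big]dr .$$
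Apply (21), substitute $\mu_r^N-f_r=z_r+y_r$, and use (27). Almost surely, the hypothesis of Lemma 8 then holds on $[t_0,t]$, for any $t_0>0$, with
$$\mu_r=\tfrac12(\mu_r^N+f_r),\qquad\ell(r)=\eta_n(\mu_r^N,f_r)+C\mathcal Y_r.$$
Letting $n\to\infty$ gives
$$\|\mu_t^N-f_t\|_*\le C\mathcal Y_t+e^{Ct}\Big(\|\mu_{t_0}^N-f_{t_0}\|_*+C\mathcal Y_{t_0}+C\int_0^t\mathcal Y_r\,dr\Big).$$
Take expectations and use (26). Then let $t_0\to0$, using right-continuity and bounded convergence. With (18), this proves (4).

*Step 4: independent data.* By (18) and (23),
$$\mathbb E\,\zeta(\mu_0^N,f_0)^2\le C\int\langle\xi\rangle^{-4}\,\mathbb E\big|(\mu_0^N-f_0)(\varphi_\xi)\big|^2d\xi\le\frac{C\,m_{10}(f_0)}N .$$
Let $E=m_2(f_0)+1$ and $\Omega=\{m_2(\mu_0^N)\le E\}$. Conditioned on $\Omega$, the process is still a Kac process. So (4) and (3) bound the contribution of $\Omega$ to (5).

By Chebyshev's inequality, $\mathbb P(\Omega^c)\le m_4(f_0)/N$. Both $\zeta(\mu^N_t,f_t)$ and $W_2(\mu^N_t,f_t)^2$ are at most $2m_2(\mu_0^N)+2m_2(f_0)$. By the Cauchy–Schwarz inequality, $\Omega^c$ contributes at most $CN^{-1/2}$. This proves (5). ∎

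## 6. Proof of the comparison (3)

The upper bound follows from $|\nabla\varphi(v)|\le1+|v|$ and the Cauchy–Schwarz inequality. The lower bound is a known extension of an inequality of Rio; see [BB]. For completeness, we give a proof based on the idea of Ilmanen's insertion lemma.

Suppose first that $f$ and $g$ have the same mean. Let $\varphi_1,\varphi_2$ be bounded continuous functions with $\varphi_1(x)-\varphi_2(y)\le|x-y|^2$. Put
$$h_1(z)=\sup_x\{\varphi_1(x)-2|x-z|^2\}+2|z|^2,\qquad h_2(z)=\inf_y\{\varphi_2(y)+2|y-z|^2\}+2|z|^2 .$$
Then $h_1$ is convex, $h_1\le h_2$, and
$$h_2(z+k)+h_2(z-k)-2h_2(z)\le8|k|^2.$$
The convex envelope $h$ of $h_2$ lies between $h_1$ and $h_2$. It inherits the last inequality, as one sees by translating all points of a convex combination by $\pm k$.

Hence $\chi=h-2|z|^2$ has a $4$-Lipschitz gradient and satisfies $\varphi_1\le\chi\le\varphi_2$. Mollifying $\chi$ and subtracting its linear part gives
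$$f(\varphi_1)-g(\varphi_2)\le(f-g)(\chi)\le4\zeta(f,g).$$
By Kantorovich duality, $W_2(f,g)^2\le4\zeta(f,g)$.

In general, translate $g$ by the difference $\bar v$ of the means, which satisfies $|\bar v|\le\min(\zeta(f,g),2\sqrt E)$. This changes $W_2^2$ by $|\bar v|^2$ and changes $\zeta$ by at most $C_E|\bar v|$. So (3) follows. ∎
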